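\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vre}{\varepsilon}
\newcommand{\til}{\widetilde}

\begin{document}

\title[Solvable groups and self-conformal fractals]{Solvable groups and Diophantine approximation on self-conformal fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a Gibbs measure on the attractor of an irreducible real-analytic conformal system in $\R^d$. For $d\ge 2$ we prove that $\mu$-almost every point has an equidistributed diagonal orbit in the space of lattices, and is therefore neither badly approximable nor Dirichlet improvable. This applies to Hausdorff measure on hyperbolic Julia sets and on limit sets of Schottky groups. For $d=1$ we prove that either almost every point has a normal continued fraction expansion, or the system consists of M\"obius maps generating a group virtually contained in $\PGL_2(\Z)$. In the latter case every point of the attractor is badly approximable. The proof reduces the problem to the rigidity of measures invariant under a two dimensional solvable group.
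\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By Dirichlet's theorem, for $z\in\R^d$ and $Q\ge1$ there are $p\in\Z^d$ and an integer $1\le q\le Q$ with $\|qz-p\|_\infty\le Q^{-1/d}$. The vector $z$ is \emph{badly approximable} if $q^{1/d}\|qz-p\|_\infty$ is bounded away from zero for $q\geq 1$ and $p\in\Z^d$. It is \emph{Dirichlet improvable} \cite{DS} if for some $\kappa<1$ and all large $Q$ one can achieve $\|qz-p\|_\infty<\kappa Q^{-1/d}$ with $1\le q<\kappa Q$. Both classes have Lebesgue measure zero. It is a well-known problem, going back to Mahler and to Kleinbock, Lindenstrauss and Weiss \cite{KLW}, to decide whether such statements persist for the natural measures on fractals.

For fractals generated by similarities much is known. Einsiedler, Fishman and Shapira \cite{EFS} treated the middle thirds set. Simmons and Weiss \cite{SiW} treated all irreducible self-similar measures, and also Bernoulli measures for systems of M\"obius maps of the line; see \cite{PS} for graph directed systems of similarities. B\'enard, He and Zhang \cite{BHZ1,BHZ2} proved Khintchine's theorem for self-similar measures, and Shao \cite{Shao} has recently extended it to images of such measures. Weights and certain self-affine measures are considered in \cite{PSS,KhLW,Zh}, and measures on the line with enough Fourier decay in \cite{DJ}.

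The results for general self-similar measures rest on the fact that the maps of the system act on the space of lattices, and so generate a random walk there. Nonlinear conformal maps have no such action. For the fractals they generate, it is known in wide generality that the natural measures are extremal \cite{Ur} and that badly approximable vectors have full dimension \cite{DFSU}. As far as we know, it has remained open whether badly approximable vectors have measure zero, for example on Julia sets. We settle this for irreducible real-analytic conformal systems.

A \emph{conformal system} in $\R^d$ consists of the following data:
\begin{itemize}
\item a finite strongly connected directed graph;
\item an open ball $D_v\subset\R^d$ for each vertex $v$;
\item for each edge $e$ from $v$ to $v'$, a real-analytic map $\varphi_e$ defined near $\overline{D_{v'}}$, with $\varphi_e(\overline{D_{v'}})\subset D_v$, whose derivative at every point is a linear similarity of ratio in $(0,1)$.
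\end{itemize}
A graph with one vertex gives an iterated function system. No separation condition is imposed. For a path $w=e_1\cdots e_k$ put $\varphi_w=\varphi_{e_1}\circ\cdots\circ\varphi_{e_k}$. An infinite path $\omega$ determines a point $\pi\omega$, the intersection of the images of the maps $\varphi_w$ over its initial segments $w$. The paths starting at $v$ give the \emph{attractor} $K_v\subset D_v$.

The system is \emph{irreducible} if, for every $v$, no nonzero real-analytic function on $D_v$ vanishes on $K_v$. For $d=1$ this just says that the sets $K_v$ are infinite. A \emph{Gibbs measure} on $K_v$ is obtained by restricting the equilibrium state of a H\"older potential to the paths starting at $v$, and pushing it forward by $\pi$. The self-conformal measures $\mu=\sum p_e(\varphi_e)_*\mu$ with $p_e>0$ are examples.

\begin{thm}\label{thm:higher}
Let $d\ge2$ and let $\mu$ be a Gibbs measure of an irreducible conformal system in $\R^d$. Then $\mu$-almost every point is neither badly approximable nor Dirichlet improvable.
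\end{thm}

\begin{cor}\label{cor:julia}
Let $J$ be one of the following sets:
\begin{itemize}
\item[(i)] the Julia set of a hyperbolic rational map, contained in $\C=\R^2$ but not in a line or a circle;
\item[(ii)] the limit set of a Schottky group, contained in $\R^d$, $d\ge2$, but not in a hyperplane or a sphere.
\end{itemize}
Then almost every point of $J$, for Hausdorff measure in dimension $\dim J$, is neither badly approximable nor Dirichlet improvable. In case (i) the same holds for the measure of maximal entropy.
\end{cor}

On the line there are exceptions, such as the set of numbers whose partial quotients are all $1$ or $2$. Call a conformal system in $\R$ \emph{arithmetic at $v$} if the maps $\varphi_w$, for $w$ a loop at $v$, are M\"obius transformations, and the group they generate has a finite index subgroup contained in $\PGL_2(\Z)$.

\begin{thm}\label{thm:line}
Let $\mu$ be a Gibbs measure on $K_v$ for an irreducible conformal system in $\R$. If the system is arithmetic at $v$, then every point of $K_v$ is badly approximable. Otherwise the fractional part of $\mu$-almost every point equidistributes under the Gauss map with respect to the Gauss measure. In particular $\mu$-almost no point is then badly approximable.
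\end{thm}

We deduce these statements from a result in homogeneous dynamics. The following notation is used throughout. Let $G=\{g\in\GL_{d+1}(\R):\det g=\pm1\}$, $G_0=\SL_{d+1}(\R)$ and $\Gamma=\GL_{d+1}(\Z)$. Then $X=G/\Gamma$ is the space of unimodular lattices, and $m$ denotes its invariant probability measure. Put
\[
a_t=\begin{pmatrix}e^{t/(d+1)}I_d&0\\0&e^{-dt/(d+1)}\end{pmatrix},\qquad
u(z)=\begin{pmatrix}I_d&z\\0&1\end{pmatrix},
\]
and let $F=\{a_t\}$ and $U=u(\R^d)$. A point $x\in X$ is \emph{generic} if $\frac1T\int_0^T\delta_{a_tx}\,dt\to m$ in the weak-* topology.

\begin{thm}\label{thm:generic}
Let $\mu$ be a Gibbs measure on $K_v$ for an irreducible conformal system in $\R^d$. Suppose either that $d\ge2$ and $x_0\in X$ is arbitrary, or that $d=1$, $x_0=\Z^2$ and the system is not arithmetic at $v$. Then $u(z)x_0$ is generic for $\mu$-almost every $z$.
\end{thm}

Our starting point is the method of Shi and Weiss \cite{SW}. They study translates of planar curves and average over time, so that limit measures are $F$-invariant. A single direction of unipotent invariance then suffices: Ratner's theorem, a theorem of Mozes and Poincar\'e recurrence exclude all intermediate measures. We use this principle in the following form.

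Let $\mathcal H$ be the set of proper closed connected subgroups $L\neq\{I\}$ of $G_0$ such that $L\cap\Gamma$ is a lattice in $L$ and some unipotent one-parameter subgroup of $L$ acts ergodically on $L/(L\cap\Gamma)$. This set is countable \cite{Ra1,DM}. For $L\in\mathcal H$ let $p_L\in\bigwedge^{\dim L}\mathfrak{sl}_{d+1}(\R)$ be a nonzero vector representing the Lie algebra of $L$, and put
\[
X_L=\{g\Gamma: g\in G,\ gp_L\text{ is fixed by }F\}.
\]

\begin{thm}\label{thm:solvable}
Let $\eta$ be a probability measure on $X$ which is invariant under $F$ and under a nontrivial one-parameter subgroup of $U$. If $\eta(X_L)=0$ for all $L\in\mathcal H$, then $\eta=m$.
\end{thm}

The argument for this statement is that of \cite{SW} and \cite{Mo}. For $d=2$ it is shown in \cite{SW} that the hypothesis on the sets $X_L$ can be omitted, and an example there shows that it is needed for $d=3$.

On a curve, unipotent invariance comes from sliding along the tangent line. A fractal offers nothing to slide along, and our main task is to find a substitute. We record each magnified piece of the fractal by a nonlinear chart, as in Sullivan's theory of scaling functions \cite{Su}. Limit measures then become families of measures on $X$ indexed by the symbolic past.

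If these measures have no atoms, Ratner's shearing argument \cite{Ra0} gives the invariance required in Theorem \ref{thm:solvable}. If they have atoms, we compare two pasts followed by the same future. The two resulting lattices repel each other unless the charts differ by a projective map. Such a relation leads to a contradiction for $d\ge2$, and to the arithmetic systems for $d=1$. The alternative between atoms and extra invariance is modelled on Benoist--Quint \cite{BQ} and Brown--Rodriguez Hertz \cite{BRH}, and the repulsion is proved with height functions in the manner of Eskin--Margulis \cite{EM}.

Our method gives no rate of convergence, so it does not yield Khintchine's theorem for these measures. In \S\ref{sec:examples} we give examples concerning the hypotheses. One of them shows that Theorem \ref{thm:line} is false for $C^\infty$ systems.

\section{Measures invariant under a solvable group}\label{sec:solvable}

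\begin{proof}[Proof of Theorem \ref{thm:solvable}]
Let $U'$ be the given one-parameter subgroup. By Ratner's theorems \cite{Ra1,Ra2}, for every $x\in X$ there is a closed connected group $H_x\supset U'$ with $\overline{U'x}=H_xx$. This orbit carries an $H_x$-invariant probability measure $m_x$, which is $U'$-ergodic, and $\eta=\int m_x\,d\eta(x)$. If $x=g\Gamma$, then $g^{-1}H_xg$ is either $G_0$ or a member of $\mathcal H$.

Let $p(x)$ be the vector in the top exterior power of the Lie algebra of $H_x$ which has unit volume with respect to $m_x$. It is defined up to sign and depends measurably on $x$. Since $F$ normalizes $U'$, we have $p(a_tx)=a_tp(x)$. By Poincar\'e recurrence, for $\eta$-almost every $x$ the vector $a_tp(x)$ tends to infinity neither as $t\to+\infty$ nor as $t\to-\infty$. As $F$ is diagonalizable, it fixes $p(x)$. So either $H_x=G_0$, or $x\in X_L$ for some $L\in\mathcal H$. The second case has measure zero, and hence $\eta=m$.
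\end{proof}

The hypothesis of Theorem \ref{thm:solvable} will be checked by means of the following fact.

\begin{lem}\label{lem:fixed}
Let $L\in\mathcal H$ and $g\in G$. The set of $c\in\R^d$ for which $u(c)gp_L$ is fixed by $F$ is a proper algebraic subset of $\R^d$.
\end{lem}

\begin{proof}
The set is clearly algebraic. Suppose it is all of $\R^d$. Then $p=gp_L$ is fixed by $F$ and by every $u(-c)a_tu(c)$, hence by $U$.

Write $E_{ij}$ for the matrix units. Each weight component of $p$ for the diagonal group is killed by all the $E_{i,d+1}$, $i\le d$. So its weight is nonnegative on each $E_{ii}-E_{d+1,d+1}$. The sum of these $d$ matrices generates $F$, and therefore all these values vanish. It follows that $p$ is also killed by each $E_{d+1,i}$, and so it is fixed by $G_0$. Then $L$ is normal in $G_0$, which is impossible.
\end{proof}

\section{Charts and good functions}\label{sec:charts}

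From now on an irreducible conformal system and a H\"older potential are fixed. The letter $C$ denotes positive constants which may change from line to line.

\subsection{Charts}
We identify $z\in\R^d$ with the line through $(-z,1)\in\R^{d+1}$. Then $G$ acts by projective maps, and $u(c)$ acts as $z\mapsto z-c$. For $d=1$ this is the usual M\"obius action conjugated by $\diag(-1,1)\in\Gamma$.

A linear similarity $\lambda$ of ratio $|\lambda|$ is induced by
\[
\til\lambda=|\lambda|^{-d/(d+1)}\diag(\lambda,1)\in G .
\]
We have $\til\lambda u(c)\til\lambda^{-1}=u(\lambda c)$, and $\til\lambda=a_t$ for $\lambda=e^tI_d$. We regard $O(d)$ as a subgroup of $G$ in this way.

Let $o_v$ be the center of $D_v$. A conformal map $\psi$ on $\overline{D_v}$ is \emph{normalized} if $\psi(o_v)=0$, $\psi'(o_v)$ is a positive scalar and $\max|\psi'|=1$. Every conformal map becomes normalized after composing it on the left with a unique similarity.

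A \emph{history} at $v$ is a path ending at $v$ which is empty, finite or infinite to the left. In the last case it is called a \emph{past}. Histories form a compact space, two of them being close when they share a long final segment. For a finite history $b$ let $\psi_b$ be the normalization of $\varphi_b$. In particular $\psi_\varnothing(z)=z-o_v$.

\begin{lem}\label{lem:charts}
There is a convex complex neighborhood $\til D_v$ of $\overline{D_v}$ on which all the $\psi_b$ are holomorphic. The map $b\mapsto\psi_b$ extends to all histories at $v$, continuously for uniform convergence on $\til D_v$. Each $\psi_b$ is conformal and normalized, and $|\psi_b'|\ge C^{-1}$ on $\overline{D_v}$.
\end{lem}

\begin{proof}
Let $\til D_v$ be the $s$-neighborhood of $\overline{D_v}$ in $\C^d$. For small $s$ there is $\rho<1$ such that each $\varphi_e$ extends holomorphically past the closure of $\til D_{v'}$, has invertible derivative of norm at most $\rho$ there, and maps $\til D_{v'}$ into $\til D_v$.

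For a path $w$ ending at $v$ put $A_w(z)=\varphi_w'(o_v)^{-1}\varphi_w'(z)$. By the chain rule,
\[
A_{ew}(z)=\varphi_w'(o_v)^{-1}\Big[\varphi_e'(\varphi_wo_v)^{-1}\varphi_e'(\varphi_wz)\Big]\varphi_w'(o_v)\,A_w(z).
\]
The bracket is $I_d+O(\rho^{|w|})$, and conjugation by a similarity preserves norms. So the $A_w^{\pm1}$ are uniformly bounded on $\til D_v$, and $A_{w'w}-A_w=O(\rho^{|w|})$ uniformly in $w'$. Integrating and normalizing gives the lemma.
\end{proof}

Let $b$ be a history at $v$ and $w$ a finite path starting at $v$. Then $\psi_b\circ\varphi_w=c+\lambda_w(b)\psi_{bw}$ for a unique vector $c$ and linear similarity $\lambda_w(b)$. Put $g_w(b)=\til{\lambda_w(b)}^{-1}u(c)$. This is continuous in $b$, and $g_{ww'}(b)=g_{w'}(bw)g_w(b)$. Moreover $\psi_{bw}=g_w(b)\circ\psi_b\circ\varphi_w$, and
\begin{equation}\label{eq:basic}
u(\psi_{bw}(z))\,g_w(b)=\til{\lambda_w(b)}^{-1}u(\psi_b(\varphi_wz)).
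\end{equation}
Since $|\lambda_w(b)|=\max|(\psi_b\circ\varphi_w)'|$, for all histories $b,b'$ at $v$ we have
\begin{equation}\label{eq:ratio}
|\lambda_w(b)|\le\rho^{|w|},\qquad |\lambda_w(b)|\le C|\lambda_w(b')|.
\end{equation}
For a nonempty history write $r(be)=|\lambda_e(b)|$. This is a continuous function with values in $(0,\rho]$.

A \emph{state} at $v$ is a pair $(b,y)$, where $b$ is a history at $v$ and $y\in X$. A path $w$ takes it to the state $(bw,g_w(b)y)$. Two states $(b,y)$ and $(b',y')$ at $v$ are \emph{equivalent} if there is $M\in G$ with $\psi_{b'}=M\circ\psi_b$ and $y'=My$. Since $\psi_b$ is an open map, the first equation determines $M$ up to sign.

For a function $f$ on $D_v$ put $\|f\|=\max_{K_v}|f|$. For histories $b,b'$ at $v$ and a square matrix $M$ of size $d+1$, let
\[
E_M(z)=E_M^{b,b'}(z)\in\R^d
\]
consist of the first $d$ entries in the last column of $u(\psi_{b'}(z))Mu(-\psi_b(z))$. It vanishes exactly when $M(-\psi_b(z),1)$ is a multiple of $(-\psi_{b'}(z),1)$. By irreducibility, for $M\in G$ we have $\|E_M\|=0$ if and only if $\psi_{b'}=M\circ\psi_b$.

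\begin{lem}\label{lem:bounded}
There is $R$ such that, for all $b,b'$, every $M\in G$ with $\|E_M^{b,b'}\|\le1$ has norm at most $R$.
\end{lem}

\begin{proof}
Otherwise, dividing by the norm and passing to a limit, we find histories $b,b'$ and a singular matrix $M\ne0$ with $E_M=0$ on $K_v$, hence on $D_v$. On a nonempty open set of $z$ the vector $M(-\psi_b(z),1)$ is nonzero. For those $z$ the image of $M$ contains $(-\psi_{b'}(z),1)$. As $\psi_{b'}$ is open, $M$ is surjective, a contradiction.
\end{proof}

\subsection{Good functions}
Write a two-sided path as $(b,\omega)$, with $b$ a past, and let $\sigma$ be the shift. Let $\PP$ be the equilibrium state on two-sided paths, and $\PP^-$ the law of $b$. We use the following standard facts \cite{Bo,PU}.
\begin{itemize}
\item $\PP$ is ergodic and has full support.
\item The conditional law $\PP_b$ of $\omega$ is defined for every past $b$, and is continuous in $b$. Every admissible first edge has probability bounded below.
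\item Given that $\omega$ starts with $w$, the rest of $\omega$ has law $\PP_{bw}$.
\item The measures $\PP_b$, for $b$ a past at $v$, are mutually equivalent, and $\pi_*\PP_b$ is equivalent to the Gibbs measure on $K_v$.
\end{itemize}

The next lemma is a symbolic version of the $(C,\alpha)$-good property of \cite{KM,KLW}.

\begin{lem}\label{lem:good}
Let $\mathcal E$ be one of the following families:
\begin{itemize}
\item[(a)] all $P\circ\psi_b$, with $b$ a history and $P$ a polynomial of degree at most $\ell$;
\item[(b)] all $f\circ\varphi_w$, with $w$ a path starting at $v$ and $f$ in a fixed finite dimensional space of analytic functions on a connected neighborhood of $\overline{D_v}$.
\end{itemize}
There are $C,\alpha>0$ such that for every nonzero $f\in\mathcal E$, every past $b_*$ at the vertex where $f$ is defined, and every $\vre>0$,
\[
\PP_{b_*}\{\omega:|f(\pi\omega)|\le\vre\|f\|\}\le C\vre^\alpha .
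\]
In case (a), $\|P\circ\psi_b\|$ is uniformly comparable to the norm of $P$.
\end{lem}

\begin{proof}
Both families are preserved by $f\mapsto f\circ\varphi_e$. We claim that every sequence $f_k/\|f_k\|$, with $0\neq f_k\in\mathcal E$, has a subsequence which converges uniformly on some $K_{v'}$ to a function analytic on $D_{v'}$.

In case (a), the claim and the last assertion follow from Lemma \ref{lem:charts} by compactness, because irreducibility gives $\|P\circ\psi_b\|>0$ for $P\ne0$.

In case (b), the claim is clear if the paths have bounded length. Fix a norm $|\cdot|_0$ on the finite dimensional space. By analyticity and compactness there is $\ell$ such that the $\ell$-jet of $f$ at any point of $\overline{D_v}$ has norm at least $C^{-1}|f|_0$. Write $\varphi_w=c+\lambda\psi_w$. Taylor's formula at $c$ gives
\[
f\circ\varphi_w=P\circ\psi_w+O(|\lambda|^{\ell+1}|f|_0),
\]
where $P$ has degree at most $\ell$ and norm at least $C^{-1}|\lambda|^\ell|f|_0$. Since $|\lambda|\to0$ as $|w|\to\infty$, the claim follows from case (a).

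The claim has two consequences. First, by irreducibility there is $s\in(0,1)$ with $\|f\circ\varphi_e\|\ge s\|f\|$ for all $f\in\mathcal E$ and all admissible $e$. Second, by equicontinuity there is $N$ such that every $f\in\mathcal E$ satisfies $|f\circ\pi|\ge\|f\|/2$ on some cylinder of length $N$. Such a cylinder has probability at least some $p_0>0$, whatever the past. Applying this to $j$ successive blocks of length $N$ gives
\[
\PP_{b_*}\big\{|f(\pi\omega)|<\tfrac12s^{Nj}\|f\|\big\}\le(1-p_0)^j ,
\]
which proves the lemma.
\end{proof}

The lemma also applies to vector valued functions, through the square of the Euclidean norm. For small $\delta>0$ it gives
\begin{equation}\label{eq:moment}
\int|f(\pi\omega)|^{-\delta}\,d\PP_{b_*}(\omega)\le C\|f\|^{-\delta}.
\end{equation}

\section{Recurrence and repulsion}\label{sec:recurrence}

In this section $b_*$ is a past at $v$ and $\omega$ has law $\PP_{b_*}$. We write $w_k$ for the first $k$ edges of $\omega$, and $\EE_k$ for conditional expectation given $w_k$. For a state $(b,y)$ at $v$ we put $y_k=g_{w_k}(b)y$.

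\begin{lem}\label{lem:drift}
Let $V_k\ge0$ be a function of $w_k$. Suppose that $\EE_kV_{k+N}\le sV_k+C$ for all $k$, where $N\geq1$ and $s<1$. Then almost surely
\[
\limsup_{n\to\infty}\frac1n\sum_{k<n}\sqrt{V_k}<\infty .
\]
\end{lem}

\begin{proof}
The expectations of the $V_k$ are bounded. So along each residue class modulo $N$, the variables $\sqrt{V_{k+N}}-\EE_k\sqrt{V_{k+N}}$ are martingale differences bounded in $L^2$, and their averages tend to zero almost surely. By Jensen's inequality, $\EE_k\sqrt{V_{k+N}}\le\sqrt s\sqrt{V_k}+\sqrt C$. Summing over $k<n$ gives
\[
(1-\sqrt s)\sum_{k<n}\sqrt{V_k}\le n\sqrt C+o(n). \qedhere
\]
\end{proof}

We first rule out escape of mass. Let $\alpha_i(y)$ be the reciprocal of the least covolume of a rank $i$ subgroup of the lattice $y$, with $\alpha_0=\alpha_{d+1}=1$.

\begin{lem}\label{lem:height}
There are $N_0,\delta,C$ and a continuous function $h\ge C^{-1}\alpha_1^\delta$ on $X$ such that, for every initial state,
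\[
\EE_kh(y_{k+N_0})\le\tfrac12h(y_k)+C .
\]
In particular the measures $\frac1n\sum_{k<n}\delta_{y_k}$ are almost surely tight.
\end{lem}

\begin{proof}
We may take $k=0$, as the constants will not depend on $b$ or $b_*$. Let $1\le i\le d$ and $0\neq p\in\bigwedge^i\R^{d+1}$. Let $P(c)$ be the orthogonal projection of $u(c)p$ to $\bigwedge^i\R^d$. This is an affine function of $c$, which depends linearly and injectively on $p$. By \eqref{eq:basic} and \eqref{eq:ratio},
\[
|g_{w_N}(b)p|\ge C^{-1}\rho^{-N/(d+1)}|P(\psi_b(\pi\omega))|.
\]
So by \eqref{eq:moment} there are $\delta$ and $N_0$ with $\EE_0|g_{w_{N_0}}(b)p|^{-\delta}\le\frac14|p|^{-\delta}$.

The rest is the construction of \cite[\S5]{EMM}, which we recall. Let $B$ bound the norms of all $g_{w_{N_0}}(b)^{\pm1}$ on all exterior powers. Let $\Delta\subset y$ be a rank $i$ subgroup of least covolume. If every other primitive rank $i$ subgroup has covolume more than $B^2$ times as large, then the image of $\Delta$ realizes $\alpha_i(y_{N_0})$. Otherwise, submodularity of the covolume gives $\alpha_i(y)^2\le B^2\alpha_{i+j}(y)\alpha_{i-j}(y)$ for some $j\ge1$. In either case
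\[
\EE_0\alpha_i(y_{N_0})^\delta\le\tfrac14\alpha_i(y)^\delta+B^{2\delta}\max_{j\ge1}\big(\alpha_{i+j}(y)\alpha_{i-j}(y)\big)^{\delta/2}.
\]
For $h=\sum_{i=0}^{d+1}\vre^{i(d+1-i)}\alpha_i^\delta$ with $\vre<1$ this yields
\[
\EE_0h(y_{N_0})\le\big(\tfrac14+dB^{2\delta}\vre\big)h(y)+2,
\]
and we take $\vre$ small. Tightness follows from Lemma \ref{lem:drift} and Mahler's criterion.
\end{proof}

We equip $X$ with the metric induced by a right invariant Riemannian metric on $G_0$.

\begin{prop}\label{prop:repel}
Let $(b,y)$ and $(b',y')$ be inequivalent states at $v$, and let $y_k,y_k'$ be their trajectories along the same path $\omega$. Then almost surely
\[
\lim_{\vre\to0}\ \limsup_{n\to\infty}\ \frac1n\#\{k<n:\dist(y_k,y_k')<\vre\}=0 .
\]
\end{prop}

\begin{proof}
Let $\mathcal M=\{M\in G:My=y'\}$. For $M\in\mathcal M$ put
\[
M_k=g_{w_k}(b')Mg_{w_k}(b)^{-1},\qquad E_{M,k}=E_{M_k}^{bw_k,\,b'w_k}.
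\]
The $M_k$ are exactly the elements of $G$ which take $y_k$ to $y_k'$. Write $\lambda=\lambda_{w_k}(b)$ and $\lambda'=\lambda_{w_k}(b')$. By \eqref{eq:basic},
\begin{equation}\label{eq:defect}
E_{M,k}=\big(|\lambda'|/|\lambda|\big)^{d/(d+1)}\,\lambda'^{-1}\,E_{M,0}\circ\varphi_{w_k}.
\end{equation}
Since the states are inequivalent, no $E_{M,0}$ is identically zero. By irreducibility $\|E_{M,k}\|>0$ for all $M$ and $k$.

The functions $|E_{M,0}|^2$ lie in one finite dimensional space of analytic functions. By \eqref{eq:defect} and Lemma \ref{lem:good}(b), the estimate \eqref{eq:moment} holds for all the $E_{M,k}$ with the same constants $C$ and $\delta$. Applying \eqref{eq:defect} from time $k$ to time $k+N$, and using \eqref{eq:ratio}, we get
\[
\|E_{M,k+N}\|\ge C^{-1}\rho^{-N}|E_{M,k}(\pi\sigma^k\omega)| .
\]
So for a large multiple $N$ of $N_0$,
\begin{equation}\label{eq:contract}
\EE_k\|E_{M,k+N}\|^{-\delta}\le\tfrac14\|E_{M,k}\|^{-\delta}.
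\end{equation}

Let $f_k$ be the sum of $\|E_{M,k}\|^{-\delta}$ over those $M\in\mathcal M$ with $\|E_{M,k}\|\le1$. This is a finite sum by Lemma \ref{lem:bounded}. By the same lemma, if $M$ contributes to $f_{k+N}$ for some continuation of $w_k$, then the norm of $M_k$ is at most a constant depending on $N$.

The number of such $M$ is at most $C\alpha_1(y_k)^A$, for some $A=A(d)$. Indeed, $y_k$ has a basis of vectors of length $O(\alpha_1(y_k)^d)$, and $M_k$ is determined by their images in $y'_k$. Also $\alpha_1(y_k')\le C\alpha_1(y_k)$ as soon as one such $M$ exists.

By \eqref{eq:contract}, each of these $M$ with $\|E_{M,k}\|>1$ contributes at most $1$ to $\EE_kf_{k+N}$. Therefore
\[
\EE_kf_{k+N}\le\tfrac14f_k+C\alpha_1(y_k)^A .
\]
Choose $\kappa\in(0,1)$ with $\alpha_1^{A\kappa}\le Ch$. Jensen's inequality gives
\[
\EE_kf_{k+N}^\kappa\le4^{-\kappa}f_k^\kappa+Ch(y_k).
\]
By Lemma \ref{lem:height}, for large $B$ the variables $V_k=f_k^\kappa+Bh(y_k)$ satisfy the hypothesis of Lemma \ref{lem:drift}.

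Finally, $\psi_{bw_k}-\psi_{b'w_k}\to0$ uniformly. If $\dist(y_k,y_k')<\vre$, then some $M_k$ is within $O(\vre)$ of the identity. For small $\vre$ and large $k$ it follows that $\|E_{M,k}\|\le C\vre$, and so $V_k\ge(C\vre)^{-\delta\kappa}$. The proposition now follows from Lemma \ref{lem:drift}.
\end{proof}

\section{Equivariant families of measures}\label{sec:families}

A measurable family $(\nu_b)$ of probability measures on $X$, indexed by pasts, is \emph{equivariant} if $\nu_{be}=g_e(b)\nu_b$ for $\PP^-$-almost every $b$ and every edge $e$ that can follow $b$. Equivariant families of finite subsets of $X$ are defined in the same way.

The mass of the largest atom of $\nu_b$ is shift invariant, hence almost surely constant. So either almost every $\nu_b$ is non-atomic, or the atoms of largest mass form an equivariant family of nonempty finite sets. We treat the two cases in turn.

\subsection{Families without atoms}
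Let $(\nu_b)$ be equivariant, with almost every $\nu_b$ non-atomic. Let $d\lambda$ be Haar measure on the group of linear similarities. Let $\bar\nu$ be the probability measure proportional to
\begin{equation}\label{eq:bar}
\int\!\!\int_{r(b)\le|\lambda|<1}\til\lambda\,u(\psi_b(\pi\omega))\,\nu_b\ d\lambda\,d\PP(b,\omega).
\end{equation}

\begin{prop}\label{prop:haar}
We have $\bar\nu=m$.
\end{prop}

We begin by building a flow. Let $\Omega$ be the space of quadruples $(b,\omega,\lambda,y)$, modulo the identifications
\[
(b,e\omega,\lambda,y)\sim(be,\omega,\lambda\lambda_e(b),g_e(b)y).
\]
By equivariance they preserve the measure $d\PP^-(b)\,d\PP_b(\omega)\,d\lambda\,d\nu_b(y)$. For each $T\in\R$, a point of $\Omega$ has exactly one representative with $e^Tr(b)\le|\lambda|<e^T$, which we call its representative \emph{at level $T$}. Restricting the measure to any one level and normalizing gives a probability measure $\hat\nu$ on $\Omega$. It is preserved by the flow $\Phi_t$ which multiplies $\lambda$ by $e^t$.

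By \eqref{eq:basic}, the lattice
\[
x=\til\lambda\,u(\psi_b(\pi\omega))\,y
\]
does not depend on the representative. Let $\beta$ be the class of $(b,\omega,\lambda)$, and write points of $\Omega$ as $\xi=(\beta,x)$. The flow acts on $x$ by $a_t$, and the law of $x$ is $\bar\nu$. The conditional law $\nu_\beta$ of $x$ given $\beta$ is a translate of $\nu_b$.

\begin{lem}\label{lem:null}
We have $\bar\nu(X_L)=0$ for every $L\in\mathcal H$, and $\nu_\beta(Ux)=0$ for almost every $(\beta,x)$.
\end{lem}

\begin{proof}
The set $X_L$ is invariant under every $\til\lambda$. Fix $b$ and $y$. If $u(\psi_b(\pi\omega))y\in X_L$, then $u(\psi_b(\pi\omega))gp_L$ is fixed by $F$ for one of the countably many $g$ with $y=g\Gamma$. By Lemmas \ref{lem:fixed} and \ref{lem:good}(a), this happens with $\PP_b$-probability zero. This proves the first assertion.

For the second, the measure $\int\delta_\beta\otimes\nu_\beta\otimes\nu_\beta\,d\beta$ is invariant under the flow. If $x'\in Ux$, then $\dist(a_{-t}x,a_{-t}x')\to0$ as $t\to\infty$. By Poincar\'e recurrence almost every such pair has $x=x'$, and the diagonal is null because $\nu_\beta$ has no atoms.
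\end{proof}

Let $\mathcal F_T$ be the $\sigma$-algebra generated by the coordinates $(b,\lambda,y)$ of the representative at level $T$. These $\sigma$-algebras decrease as $T$ increases, and the flow permutes them. The atom of $\xi=(\beta,x)$ is obtained by replacing $\omega$ by an arbitrary $\omega'$, and its conditional measure is $\PP_b$. This replacement moves $x$ to $u(c)x$, where
\begin{equation}\label{eq:c}
c=c(\omega')=\lambda\big(\psi_b(\pi\omega')-\psi_b(\pi\omega)\big),\qquad |c|\le Ce^T .
\end{equation}
What matters is that $c(\omega')$ and $\PP_b$ depend on $\beta$ but not on $x$.

The conditional law of $x$ given $\mathcal F_T$ is
\[
\theta^T_\xi=\int\delta_{u(c(\omega'))x}\,d\PP_b(\omega').
\]
By the reverse martingale theorem, as $T\to\infty$ through the integers, $\theta^T_\xi$ converges almost everywhere to the conditional law $\theta_\xi$ of $x$ given $\bigcap_T\mathcal F_T$. For each $t$ we have $\theta_{\Phi_t\xi}=a_t\theta_\xi$ almost everywhere.

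\begin{lem}\label{lem:shear}
For almost every $\xi$, the measure $\theta_\xi$ is invariant under a nontrivial one-parameter subgroup of $U$.
\end{lem}

\begin{proof}
Fix $0<\vre<1/8$. By Egorov's theorem there is a set $\Omega_1$ of measure at least $1-\vre^2$ on which $\theta^T_\xi(\phi)\to\theta_\xi(\phi)$ uniformly, for each $\phi\in C_c(X)$. Let $\Omega_2$ be the set of $\xi$ at which $\theta_\xi$ is defined and $\hat\nu(\Omega_1\mid\mathcal F_T)\ge1-\vre$ for all integers $T\ge0$. By Doob's maximal inequality $\hat\nu(\Omega_2)\ge1-\vre$. So it suffices to treat almost every $\xi=(\beta,x)\in\Omega_2$.

For almost every such point, $(x,\theta_\xi)$ lies in the support of the image of $\nu_\beta$, restricted to the fiber of $\Omega_2$, under the map $x'\mapsto(x',\theta_{(\beta,x')})$. By Lemma \ref{lem:null} we can therefore choose $g_k\in G_0\smallsetminus U$ with
\[
g_k\to I,\qquad(\beta,g_kx)\in\Omega_2,\qquad\theta_{(\beta,g_kx)}\to\theta_\xi .
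\]
The centralizer of $U$ in $G$ is $\pm U$. So for large $k$ the map
\[
P_k(c)=u(c)g_ku(-c)-I
\]
is a nonconstant polynomial of degree at most two.

Fix a small $\delta>0$. Let $T_k$ be the largest integer such that $|P_k|\le\delta$ on the ball of radius $e^{T_k}$. Then $T_k\to\infty$, and the maximum of $|P_k|$ on this ball is comparable to $\delta$.

Take the representative of $\beta$ at level $T_k$, for which $|\lambda|$ is comparable to $e^{T_k}$. By Lemma \ref{lem:good}(a), with $\PP_b$-probability at least $1/2$ the vector \eqref{eq:c} satisfies
\begin{equation}\label{eq:size}
C^{-1}\delta\le|P_k(c(\omega'))|\le C\delta,
\end{equation}
where $C$ does not depend on $k$ or $\delta$. With probability at least $1-2\vre$, replacing $\omega$ by $\omega'$ moves both $(\beta,x)$ and $(\beta,g_kx)$ into $\Omega_1$. Choose $\omega'$ with both properties and put $c_k=c(\omega')$. We obtain two points of $\Omega_1$,
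\[
\xi_k=(\beta_k,x_k),\qquad\xi_k'=(\beta_k,h_kx_k),\qquad\text{where }h_k=u(c_k)g_ku(-c_k).
\]
They lie in the same $\mathcal F_{T_k}$-atoms as $\xi$ and $(\beta,g_kx)$ respectively. Hence
\begin{equation}\label{eq:theta}
\theta_{\xi_k}=\theta_\xi,\qquad\theta_{\xi_k'}\to\theta_\xi .
\end{equation}

Pass to a subsequence with $h_k\to h$. The polynomials $P_k(e^{T_k}\,\cdot\,)$ are bounded, and so is $e^{-T_k}c_k$. So for each fixed $c$,
\[
u(c)h_ku(-c)-h_k=P_k(c_k+c)-P_k(c_k)\to0 .
\]
Thus $h$ centralizes $U$. By \eqref{eq:size}, if $\delta$ is small then $h\in U$ and $0<|h-I|\le C\delta$.

Fix $T$ and $\phi\in C_c(X)$. The points $\xi_k$ and $\xi_k'$ have the same first coordinate, so $\theta^T_{\xi_k}$ and $\theta^T_{\xi'_k}$ are averages over the same translations $u(c)$, with $|c|\le Ce^T$. Since $h$ commutes with these translations and $h_k\to h$, uniform continuity of $\phi$ gives
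\[
\theta^T_{\xi_k'}(\phi)-\theta^T_{\xi_k}(\phi\circ h)\to0\qquad\text{as }k\to\infty .
\]
Now let $T\to\infty$. By uniform convergence on $\Omega_1$ and \eqref{eq:theta}, we get $\theta_\xi(\phi)=\theta_\xi(\phi\circ h)$. So $h$ preserves $\theta_\xi$. As $\delta$ was arbitrarily small, the stabilizer of $\theta_\xi$ in $U$ is a closed subgroup which is not discrete, and it contains a line.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:haar}]
Let $W(\xi)$ be the largest linear subspace of $\R^d$ such that $u(W(\xi))$ preserves $\theta_\xi$. It is almost surely nonzero, and it is measurable with respect to $\bigcap_T\mathcal F_T$. It is invariant under the flow, because $a_t$ acts on $U$ by scalars.

The conditional law $\eta_W$ of $x$ given $W(\xi)=W$ is therefore $F$-invariant. It is also $u(W)$-invariant, being an average of measures $\theta_\xi$ with $W(\xi)=W$. By Lemma \ref{lem:null}, almost every $\eta_W$ gives measure zero to all the sets $X_L$. Theorem \ref{thm:solvable} gives $\eta_W=m$, and hence $\bar\nu=m$.
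\end{proof}

\subsection{Families of finite sets}

\begin{prop}\label{prop:finite}
Let $S(b)$ be an equivariant family of nonempty finite subsets of $X$. Then $d=1$. After a change on a null set, $S$ is continuous and is equivariant everywhere. For every past $b$ at $v$ and every loop $w$ at $v$ there is $N_w\in G$ with
\begin{equation}\label{eq:N}
\psi_b\circ\varphi_w=N_w\circ\psi_b,\qquad N_wS(b)=S(b).
\end{equation}
Moreover, for each past $b$ there is a countable set $Y(b)\subset X$ which contains $S(b)$ for all continuous equivariant families $S$.
\end{prop}

\begin{proof}
We start with an argument of Liv\v{s}ic type. By Lusin's theorem, $S$ is continuous on a compact set $\mathcal K$ of pasts with $\PP^-(\mathcal K)\ge3/4$. Take a typical pair $b,b'$ of pasts at the same vertex. Recall that $\PP_b$ and $\PP_{b'}$ are equivalent. By the ergodic theorem, for almost every $\omega$ both $bw_k$ and $b'w_k$ lie in $\mathcal K$ for a set of $k$ of lower density at least $1/2$. Along this set, the Hausdorff distance between
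\[
S(bw_k)=g_{w_k}(b)S(b)\quad\text{and}\quad S(b'w_k)=g_{w_k}(b')S(b')
\]
tends to zero.

By Proposition \ref{prop:repel}, for each $y\in S(b)$ there must be $y'\in S(b')$ such that $(b,y)$ and $(b',y')$ are equivalent. The same holds with $b$ and $b'$ interchanged. The matrix realizing an equivalence depends, up to sign, only on $b$ and $b'$. So there is $M\in G$ with
\begin{equation}\label{eq:M}
\psi_{b'}=M\circ\psi_b,\qquad S(b')=MS(b).
\end{equation}

At each vertex, fix $b$ such that \eqref{eq:M} holds for almost every $b'$. The matrices $M$ are bounded by Lemma \ref{lem:bounded}, they are unique up to sign, and $\PP^-$ has full support. So $\pm M$ extends to a continuous function of $b'$ satisfying the first equation in \eqref{eq:M}, and we redefine $S$ by the second. Now $S$ is continuous, equivariance holds everywhere, and \eqref{eq:M} holds for all pairs of pasts at the same vertex.

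Applying \eqref{eq:M} with $b'=bw$ gives \eqref{eq:N}, with $N_w=g_w(b)^{-1}M$. If $z_w=\pi(www\cdots)$, then $\psi_b(z_w)$ is an attracting fixed point of $N_w$. The points $z_w$ are dense in $K_v$.

Suppose that $d\ge2$. The projective map $M$ in \eqref{eq:M} is conformal near $0$. Since the charts are normalized, it has the form $z\mapsto sz/(1+l(z))$, with $s>0$ and $l$ linear. Its derivative at $z$ is a multiple of
\[
I_d-\frac{z\otimes l}{1+l(z)} .
\]
This matrix fixes the nonzero subspace $\ker l$ pointwise and has determinant $(1+l(z))^{-1}$. It can be a similarity for all $z$ near $0$ only if $l=0$. The normalization then gives $s=1$.

So every $N_w$ acts as a contracting similarity. The group generated by the $N_w$ preserves the finite set $S(b)$, and is therefore discrete. If $N_{w'}$ moved the fixed point of $N_w$, the elements $N_w^kN_{w'}N_w^{-k}$, $k\geq0$, would form an infinite bounded set. Hence all the points $\psi_b(z_w)$ coincide, and $\psi_b$ is constant on $K_v$. This contradicts irreducibility, so $d=1$.

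It remains to find $Y(b)$. The matrices $\pm N_w$ do not depend on $S$. If $g\Gamma\in S(b)$, then some positive power of $g^{-1}N_wg$ is a nonscalar element of $\Gamma$, and it fixes $g^{-1}\psi_b(z_w)$. So $g^{-1}\psi_b(z_w)$ is an algebraic point of the projective line. Choose three loops for which the points $\psi_b(z_w)$ are distinct. A M\"obius map is determined by its values at three points, so there are only countably many possibilities for $g$.
\end{proof}

\section{Equidistribution of typical orbits}\label{sec:proofs}

Let $\omega$ be a path starting at $v$, let $z=\pi\omega$, and let $x_0\in X$. Starting from the state $(\varnothing,y_0)$ with $y_0=u(o_v)x_0$, we obtain states $(w_k,y_k)$. Put $t_k=-\log|\lambda_{w_k}(\varnothing)|$. By \eqref{eq:basic},
\begin{equation}\label{eq:orbit}
u\big(\psi_{w_k}(\pi\sigma^k\omega)\big)y_k\in O(d)\,a_{t_k}u(z)x_0,\qquad t_k-t_{k-1}=-\log r(w_k).
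\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Fix a past $b_*$ at $v$ and let $\omega$ have law $\PP_{b_*}$. Let $\nu_n$ be the empirical measure of the triples $(b_*w_k,\sigma^k\omega,y_k)$, $k<n$. Almost every $\omega$ has the following properties.
\begin{itemize}
\item[(i)] The sequence $\nu_n$ is tight. This is Lemma \ref{lem:height}.
\item[(ii)] The projections of the $\nu_n$ to two-sided paths converge to $\PP$. This follows from the ergodic theorem and the equivalence of the measures $\PP_b$.
\item[(iii)] For every finite path $w$, with cylinder $[w]$, and every continuous compactly supported $\phi$, the averages of
\[
\phi(b_*w_k,y_k)\big(1_{[w]}(\sigma^k\omega)-\PP_{b_*w_k}[w]\big)
\]
tend to zero. Indeed, these are bounded martingale differences along each residue class modulo $|w|$, and it is enough to consider countably many $\phi$.
\item[(iv)] If $d=1$, the conclusion of Proposition \ref{prop:repel} holds for $(\varnothing,y_0)$ and every state $(b_*,y')$ with $y'\in Y(b_*)$ which is not equivalent to it. Here $Y(b_*)$ is taken to be empty if there are no equivariant families of nonempty finite sets.
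\end{itemize}
Fix such an $\omega$. Let $\eta$ be a weak-* limit of $\frac1T\int_0^T\delta_{a_tu(z)x_0}\,dt$ along a sequence $T_j\to\infty$. Choose $n_j$ with $t_{n_j}\le T_j<t_{n_j+1}$, and pass to a subsequence along which $\nu_{n_j}$ converges to a measure $\nu$.

By (i), (ii) and (iii), $\nu$ is a probability measure of the form $d\PP^-(b)\,d\PP_b(\omega')\,d\nu_b(y)$. We have $y_{k+1}=g_e(w_k)y_k$, where $e$ is the next edge, and $g_e(w_k)g_e(b_*w_k)^{-1}\to I$. So $\nu$ is invariant under the map
\[
(b,e\omega',y)\mapsto(be,\omega',g_e(b)y).
\]
This says that the family $(\nu_b)$ is equivariant.

We claim that almost every $\nu_b$ is non-atomic. Otherwise, by Proposition \ref{prop:finite}, we have $d=1$, and $\nu$ gives positive mass to the set $\{y\in S(b)\}$ for a continuous equivariant family $S$. So for every $\vre>0$, the set of $k$ with
\[
\dist\big(y_k,\,g_{w_k}(b_*)S(b_*)\big)<\vre
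\]
has upper density at least this mass. By (iv), the state $(\varnothing,y_0)$ is equivalent to $(b_*,y')$ for some $y'\in S(b_*)$.

Since $x_0=\Z^2$, this means that $\psi_{b_*}$ is the M\"obius map given by some $M\in G$ with $M\Z^2\in S(b_*)$. By \eqref{eq:N}, for every loop $w$ at $v$ the map $\varphi_w$ is the M\"obius map $M^{-1}N_wM$. These maps preserve the finite set $M^{-1}S(b_*)$, which contains $\Z^2$. Thus the system is arithmetic at $v$, contrary to our assumption. The claim follows.

Let $\phi\in C_c(X)$ be $O(d)$-invariant. By \eqref{eq:orbit},
\[
\int_{t_{k-1}}^{t_k}\phi(a_tu(z)x_0)\,dt=\int_{\log r(w_k)}^0\phi\big(a_su(\psi_{w_k}(\pi\sigma^k\omega))y_k\big)\,ds .
\]
Replacing $w_k$ by $b_*w_k$ changes the right hand side, and also $\log r(w_k)$, by $o(1)$. Summing over $k\le n_j$ and comparing with \eqref{eq:bar}, we find that $\eta(\phi)=\bar\nu(\phi)$. By Proposition \ref{prop:haar},
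\[
\int_{O(d)}\gamma\eta\,d\gamma=m .
\]
In particular $\eta$ is a probability measure. Each $\gamma\eta$ is $F$-invariant, and $m$ is $F$-ergodic by Moore's theorem. So $\gamma\eta=m$ for almost every $\gamma$, and hence $\eta=m$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:higher} and \ref{thm:line}]
If $u(z)\Z^{d+1}$ is generic, then its forward orbit is dense. So $z$ is not badly approximable \cite{Da} and not Dirichlet improvable \cite[Prop.~2.1]{KW}. For $d=1$, genericity also implies equidistribution under the Gauss map \cite[\S13]{SiW}. In view of Theorem \ref{thm:generic}, only the arithmetic case remains.

Suppose the system is arithmetic at $v$. For a loop $w$ at $v$, let $\hat\varphi_w\in G$ induce $\varphi_w$. The lattices $\hat\varphi_w^{-1}\Z^2$ form a finite set. The matrix
\[
M=g_w(\varnothing)u(o_v)\hat\varphi_wu(-o_v)
\]
satisfies $\psi_w=M\circ\psi_\varnothing$, so it is bounded independently of $w$ by Lemma \ref{lem:bounded}. Hence the lattices
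\[
g_w(\varnothing)u(o_v)\Z^2=Mu(o_v)\hat\varphi_w^{-1}\Z^2
\]
stay in a compact set. Every path starting at $v$ can be completed to a loop by adding boundedly many edges, so the same is true of all the lattices $y_k$. By \eqref{eq:orbit}, the forward orbit of $u(z)\Z^2$ is bounded for every $z\in K_v$. So $z$ is badly approximable by \cite{Da}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:julia}]
In both cases $J$ carries an expanding conformal map with Markov partitions of arbitrarily small diameter. Take the inverse branches of a high iterate, on small balls around the elements of such a partition. They form a conformal system whose attractors are the elements of the partition. On each element, the measures in the statement are equivalent to Gibbs measures \cite{PU,MU}.

It remains to check irreducibility. Suppose that a nonzero analytic function vanishes on $K_v$. Some partial derivative of it, possibly of order zero, vanishes on $K_v$ and has nonzero gradient at a point of $K_v$. So a nonempty relatively open subset of $J$ lies in a smooth hypersurface.

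In case (i), the forward images of this subset cover $J$, and $J$ contains no critical points. So $J$ lies in a smooth curve near each of its points. The multipliers of all repelling periodic points are then real. By a theorem of Eremenko and van Strien \cite{EvS}, a rational map with this property is a Latt\`es map or has its Julia set in a line or a circle. Both possibilities are excluded.

In case (ii), the subset contains the attracting fixed point of a group element. After a M\"obius change of coordinates, this element is a linear contraction $\lambda$. For $z\in J\smallsetminus\{\infty\}$, the distance from $\lambda^kz$ to the tangent hyperplane at $0$ is $o(|\lambda|^k)$. Letting $k\to\infty$ so that $(\lambda/|\lambda|)^k\to I_d$, we see that $z$ lies in this hyperplane. So in the original coordinates $J$ lies in a hyperplane or a sphere, a contradiction.
\end{proof}

\section{Some examples}\label{sec:examples}

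\subsection{Images of a continued fraction Cantor set}\label{sub:cf}
The maps $\varphi_i(z)=1/(i+z)$, $i=1,2$, on $D=(1/4,1)$ form an arithmetic system. Its attractor $K$ consists of the numbers with partial quotients in $\{1,2\}$. Let $f$ be real-analytic with $f'\ne0$ on $\overline D$. For large $N$, the maps $f\circ\varphi_w\circ f^{-1}$ with $|w|=N$ form a conformal system on $f(D)$.

Suppose this system is arithmetic. Then $f$ conjugates one M\"obius map to another near an attracting fixed point, so $f$ is M\"obius by uniqueness of linearizing coordinates. It also conjugates a Zariski dense subgroup of $\PGL_2(\Z)$ into $\PGL_2(\Z)$, and hence $f\in\PGL_2(\Q)$.

For every other $f$, Theorem \ref{thm:line} shows that $f(z)$ has a normal continued fraction expansion for almost every $z\in K$, with respect to any Gibbs measure. This applies for instance to $f(z)=z^2$ and Hausdorff measure. For M\"obius $f$ and Bernoulli measures this was shown in \cite{SiW}.

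\subsection{Analyticity in Theorem \ref{thm:line}}
The sets $\varphi_1(\overline D)$ and $\varphi_2(\overline D)$ above are disjoint intervals. Let $f$ be a $C^\infty$ diffeomorphism of $\R$ which is the identity on the first, and a translation by a small irrational number on the second. Conjugating a high iterate of the system by $f$ gives a $C^\infty$ contracting system with attractor $f(K)$.

All points of $f(\varphi_1K)$ are badly approximable. By \S\ref{sub:cf}, almost all points of $f(\varphi_2K)$ have normal expansions. Both sets have positive measure for every Gibbs measure, so the dichotomy of Theorem \ref{thm:line} fails for smooth systems.

\subsection{Irreducibility in Theorem \ref{thm:higher}}
The middle thirds set, placed on a coordinate axis of $\R^2$, is the attractor of a conformal system, and all its points are Dirichlet improvable. So some nondegeneracy hypothesis is necessary. Ours also excludes attractors lying in curved hypersurfaces, such as Julia sets contained in a circle. We have not treated that case.

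\begin{thebibliography}{KhLW}

\bibitem[BHZ1]{BHZ1} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}, J. Amer. Math. Soc. 39 (2026), 587--623.

\bibitem[BHZ2]{BHZ2} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\R^d$}, arXiv:2508.09076.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem[Bo]{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[BRH]{BRH} A. Brown and F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).

\bibitem[Da]{Da} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. 359 (1985).

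\bibitem[DM]{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).

\bibitem[DFSU]{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{Badly approximable vectors and fractals defined by conformal dynamical systems}, arXiv:1603.01467.

\bibitem[DJ]{DJ} S. Datta and S. Jana, \emph{On Fourier asymptotics and effective equidistribution}, preprint, 2024.

\bibitem[DS]{DS} H. Davenport and W. M. Schmidt, \emph{Dirichlet's theorem on diophantine approximation II}, Acta Arith. 16 (1970).

\bibitem[EFS]{EFS} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. 21 (2011).

\bibitem[EvS]{EvS} A. Eremenko and S. van Strien, \emph{Rational maps with real multipliers}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[EM]{EM} A. Eskin and G. A. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in: Random walks and geometry, de Gruyter, 2004.

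\bibitem[EMM]{EMM} A. Eskin, G. A. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem[KhLW]{KhLW} O. Khalil, M. Luethi and B. Weiss, \emph{Measure rigidity and equidistribution for fractal carpets}, arXiv:2502.19552.

\bibitem[KLW]{KLW} D. Kleinbock, E. Lindenstrauss and B. Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. 10 (2004).

\bibitem[KM]{KM} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem[KW]{KW} D. Kleinbock and B. Weiss, \emph{Dirichlet's theorem on diophantine approximation and homogeneous flows}, J. Mod. Dyn. 2 (2008).

\bibitem[MU]{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge Univ. Press, 2003.

\bibitem[Mo]{Mo} S. Mozes, \emph{Epimorphic subgroups and invariant measures}, Ergodic Theory Dynam. Systems 15 (1995).

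\bibitem[PS]{PS} R. Prohaska and C. Sert, \emph{Markov random walks on homogeneous spaces and Diophantine approximation on fractals}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[PSS]{PSS} R. Prohaska, C. Sert and R. Shi, \emph{Expanding measures: random walks and rigidity on homogeneous spaces}, arXiv:2104.09546.

\bibitem[PU]{PU} F. Przytycki and M. Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, Cambridge Univ. Press, 2010.

\bibitem[Ra0]{Ra0} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem[Ra1]{Ra1} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem[Ra2]{Ra2} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Sh]{Shao} L. Shao, \emph{Khintchine dichotomy for images of self-similar measures and almost random walks}, arXiv:2610.13099.

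\bibitem[SW]{SW} R. Shi and B. Weiss, \emph{Invariant measures for solvable groups and Diophantine approximation}, arXiv preprint, 2014.

\bibitem[SiW]{SiW} D. Simmons and B. Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. 216 (2019).

\bibitem[Su]{Su} D. Sullivan, \emph{Differentiable structures on fractal-like sets, determined by intrinsic scaling functions on dual Cantor sets}, Proc. Sympos. Pure Math. 48 (1988).

\bibitem[Ur]{Ur} M. Urba\'nski, \emph{Diophantine approximation and self-conformal measures}, J. Number Theory 110 (2005).

\bibitem[Zh]{Zh} H. Zhang, \emph{On effective equidistribution for product-type self-affine measures}, arXiv:2610.22001.

\end{thebibliography}

\end{document}
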